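# Directed polymers are log-concave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the annealed path of a directed polymer in a Gaussian environment has a log-concave law in every dimension, and that its free energy plus an independent Gumbel variable is bi-log-concave. The free energy therefore has exponential tails on the scale of its own standard deviation, with absolute constants. We deduce the KPZ relation $\chi=2\xi-1$ and the replica relation at every length, up to logarithmic factors and with no hypothesis on exponents. In dimension $1+1$, the directed geodesic and the KPZ scaling function are log-concave, and the rescaled two-point function of the stochastic Burgers equation converges uniformly.

*Keywords:* bi-log-concave; Chernoff's density; directed landscape; directed polymer; KPZ relation; log-concave; Prékopa's theorem

## 1. Introduction: Three limit theorems

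The first of our three limit theorems is the central limit theorem. Its limit is log-concave by inspection.

The second comes from monotone regression. The pointwise error of the isotonic estimator, multiplied by the cube root of the sample size, converges to a multiple of
$$Z=\operatorname{argmax}\{W(t)-t^2\},$$
where $W$ is two-sided Brownian motion. This variable goes back to Chernoff [13], and Groeneboom [23] expressed its density through Airy functions. Balabdaoui and Wellner [5] used that formula to prove that the density is log-concave. Their conjecture that it is strongly log-concave was recently proved by Zhang and Zhou [35].

The third arises when Chernoff's competition between noise and a parabola is repeated many times. Let $F_1,F_2,\dots$ be i.i.d. continuous, centered, stationary Gaussian fields on $\mathbb R^d$. Let $\mathbf E$ denote expectation for a random walk $S$ with $N(0,I_d)$ steps, conditioned on $S_0=S_n=0$. The *free energy* is
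$$h_n=\log \mathbf E\exp\sum_{k=1}^{n-1}F_k(S_k).\tag{1.1}$$
The *polymer measure* $\nu$ is the law of the bridge reweighted by this exponential, and its average over the fields is the *annealed law*. The inverse temperature is absorbed in the $F_k$. For $n=2$, the polymer is a smoothed version of $\operatorname{argmax}\{F_1(x)-|x|^2\}$. With $S$ following the annealed law, put
$$\Delta_n^2=\operatorname{Var}h_n+\pi^2/6,\qquad \sigma_n^2=\max_{k}E|S_k|^2 .$$
The constant $\pi^2/6$ is the variance of a Gumbel variable that will appear below.

For $d=1$, the theory of Kardar, Parisi and Zhang (KPZ) [27] predicts $\Delta_n\asymp n^{1/3}$ and $\sigma_n\asymp n^{2/3}$. For the continuum polymer in white noise the limit theorem is known. With $\mathcal A$ the stationary Airy$_2$ process, it produces the following laws.

- The polymer endpoint $\mathcal M=\operatorname{argmax}\{\mathcal A(u)-u^2\}$; see Moreno Flores, Quastel and Remenik [29].
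- The variable $\mathcal K=\operatorname{argmax}\{\mathcal A(u)+\sqrt2W(u)-u^2\}$, with $W$ independent of $\mathcal A$. Its density is the scaling function $f_{\rm KPZ}$ of Prähofer and Spohn [31]; see Maes and Thiery [28].
- The geodesic $\Pi\in C[0,1]$ from $(0,0)$ to $(0,1)$ in the directed landscape of Dauvergne, Ortmann and Virág [18].

For (1.1) no exact formula is available, and the exponents in $\Delta_n\approx n^\chi$ and $\sigma_n\approx n^\xi$ are unknown. Three things are nevertheless expected in every dimension.

- *One scale.* The variables $h_n-Eh_n$ and $S_k$ have exponential tails on the scales $\Delta_n$ and $\sigma_n$.
- *The KPZ relation.* $\sigma_n^2/n\approx\Delta_n$, that is, $\chi=2\xi-1$.
- *The replica relation* of Kardar [26] and Zhang [36]. The size of $\Delta_n$ can be read from the growth rate of $Ee^{\theta h_n}$ for small $\theta$.

Gaussian concentration controls $h_n$ only on the scale $\sqrt n$. An inequality of Paouris and Valettas [30] gives the lower tail on the correct scale, so the difficulty is the upper tail.

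Chatterjee [12] proved the KPZ relation in first-passage percolation, assuming that exponents defined by tails and by variances exist and agree. Auffinger and Damron [3] gave a conditional proof for polymers. Dembin, Elboim, Hadas and Peled [19] proved unconditional versions of the relation for ground states of models like (1.1). The closest earlier result is that of Basu, Sidoravicius and Sly [8] on rotationally invariant first-passage percolation in the plane. By a multiscale argument they obtained stretched exponential tails on the scale of the standard deviation, and scaling relations up to constants.

Log-concavity has entered KPZ theory through the heights of solvable models. Baslingker and Krishnapur [7] proved it for the Tracy–Widom laws and the Airy$_2$ process, and Huang and Yang [25] for half-space Airy line ensembles.

We show here that the property found in [5] needs no solvability and holds for the whole polymer. We then use it to prove the three statements above in every dimension, the last two up to logarithms. Section 2 establishes log-concavity and the tail bounds. Section 3 proves the scaling relations. Section 4 treats $\mathcal M$, $\mathcal K$ and $\Pi$, and Section 5 lists some open problems.

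## 2. Directed polymers are log-concave

We use the following facts from Borell [10].

- A law on $\mathbb R^N$ is log-concave if and only if it has a log-concave density on the affine hull of its support.
- Log-concavity is preserved by products, linear maps and weak limits.
- A law on $C[0,1]$ is log-concave if its finite-dimensional marginals are.

Following Dümbgen, Kolesnyk and Wilke [21], call a real random variable $Y$ *bi-log-concave* if both $P(Y\le y)$ and $P(Y>y)$ are log-concave in $y$.

Let $Q(x)=\frac12\langle x,Ax\rangle$ be a positive definite quadratic form on $\mathbb R^N$. Let $X$ be a continuous centered Gaussian field on $\mathbb R^N$ with stationary increments. Fernique's theorem and the Borel–Cantelli lemma give $X(x)=O(|x|\log|x|)$ almost surely, so we may define
$$\mathcal Z=\int e^{X(x)-Q(x)}\,dx,\qquad H=\log\mathcal Z .$$
Given $X$, let $S$ have density $e^{X-Q}/\mathcal Z$. Let $\Gamma$ be independent of $(X,S)$, with $P(\Gamma\le y)=\exp(-e^{-y})$, and put $Y=H+\Gamma$.

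**Theorem 2.1.**

(a) *The vector $S$ has a log-concave density.*

(b) *If $X$ is stationary, then $(S,\,Y+Q(S))$ has a log-concave density on $\mathbb R^{N+1}$, and $Y$ is bi-log-concave.*

The polymer (1.1) is the case
$$N=d(n-1),\qquad X(x)=\sum_{k}F_k(x_k),\qquad Q(x)=\tfrac12\sum_k|x_k-x_{k-1}|^2 .$$
Here $X$ is stationary on $\mathbb R^N$ because the $F_k$ can be shifted separately, and $h_n-H$ is a constant. This symmetry is also the basis of [4, 19]. Replacing the path by any finite graph with a pinned boundary gives the elastic manifolds of [19].

We need two classical results.

**Theorem 2.2** (Prékopa [32]). *If $\Psi(u,v)$ is log-concave on $\mathbb R^a\times\mathbb R^b$, then $\int\Psi(u,v)\,dv$ is log-concave in $u$.*

**Theorem 2.3** (Ehrhard [22]; see also [30]). *A convex function of a Gaussian vector has the law of $g(\mathsf N)$, where $\mathsf N\sim N(0,1)$ and $g$ is convex and nondecreasing.*

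**Proposition 2.1.** *Let $I(u)=\int\exp\{X(t)-Q(t)-\langle u,t\rangle\}\,dt$. For $a\in\{0,1\}$, the functions*
$$u\mapsto E\,\frac{e^{X(0)}}{I(u)},\qquad (u,\ell)\mapsto E\exp\{aX(0)-e^{-\ell}I(u)\}$$
*are log-concave.*

*Proof.* Replace $I(u)$ by its Riemann sum over $m^{-1}\mathbb Z^N\cap\{|t|\le R\}$, where $R\ge1$. The sum involves finitely many values of $X$, which we write as linear functions of a standard Gaussian vector $v$.

Both the sum and $e^{-\ell}$ times the sum are sums of exponentials of affine functions of $(u,\ell,v)$. They are therefore log-convex, and in particular convex. Hence both integrands are log-concave in $(u,\ell,v)$, and Theorem 2.2 applies.

Now let $m\to\infty$ and then $R\to\infty$. The first integrand is at most $C_u\exp\sup_{|t|\le1}|X(t)-X(0)|$, and the second is at most $e^{aX(0)}$. Both bounds are integrable, so the expectations converge pointwise. Log-concavity passes to the limit. ∎

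*Proof of Theorem 2.1.* We move the origin to the sampled point, as in the formula of Dieker and Yakir [20] for Pickands' constant. Since
$$Q(x+t)-Q(x)=Q(t)+\langle Ax,t\rangle,\tag{2.1}$$
the density of $S$ at $x$ is
$$E\Big[\Big(\int e^{X(x+t)-X(x)-Q(t)-\langle Ax,t\rangle}dt\Big)^{-1}\Big]=E\,\frac{e^{X(0)}}{I(Ax)} .$$
The equality uses stationarity of the increments. Proposition 2.1 gives (a).

Given $X$, the variables $S$ and $Y$ are independent, and $Y$ has distribution function $\exp(-e^{-y}\mathcal Z)$. So $(S,Y)$ has density
$$E\big[e^{X(x)-Q(x)-y}\exp(-e^{-y}\mathcal Z)\big].$$
Substitute $\ell=y+Q(x)$, a change of variables with Jacobian one. By (2.1),
$$e^{-y}\mathcal Z=e^{-\ell}\int e^{X(x+t)-Q(t)-\langle Ax,t\rangle}dt .$$
If $X$ is stationary, the density of $(S,Y+Q(S))$ is therefore
$$p(x,\ell)=e^{-\ell}\,E\exp\{X(0)-e^{-\ell}I(Ax)\},$$
which is log-concave by Proposition 2.1. Next,
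$$P(Y>y)=\iint p(x,\ell)\,\mathbf 1\{\ell-Q(x)>y\}\,dx\,d\ell .$$
The set $\{(x,\ell,y):\ell-Q(x)>y\}$ is convex, so this function is log-concave by Theorem 2.2. Finally, $P(Y\le y)=E\exp\{-e^{-y}I(0)\}$ is log-concave by Proposition 2.1. ∎

Thus $H$ is a convex function of the environment, while $Y$ is a *concave* function of a different log-concave vector. The first description controls the lower tail, and the second controls the upper tail.

**Corollary 2.1.** *Suppose that $X$ is stationary, and let $\Delta^2=\operatorname{Var}H+\pi^2/6$.*

(a) $E\exp\{|H-EH|/(10\Delta)\}\le2$.

(b) $P(a\le H\le a+r)\le3(r+2)/\Delta$ *for all $a\in\mathbb R$ and $r\ge0$.*

(c) *If $\Delta\ge40$, then $P\{H-EH\ge(r/20-1)\Delta\}\ge e^{-2r^2}$ for all $r\ge1$.*

(d) *For every nonzero seminorm and all $r\ge0$, $P(\|S\|\ge rE\|S\|)\le2e^{-cr}$, where $c>0$ is an absolute constant.*

*Proof.* The variable $Y$ has a smooth positive density $f$. Let $G$ be its distribution function and $m$ its median, and put $b=2f(m)$. By Theorem 2.1, $f/G$ is nonincreasing and $f/(1-G)$ is nondecreasing. Both equal $b$ at $m$. It follows that
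$$\sup f\le b,\qquad P(|Y-m|\ge r)\le e^{-br}.$$
Since $\operatorname{Var}Y=\Delta^2$, these bounds give $1/(12b^2)\le\Delta^2\le2/b^2$. Also $|EY-m|\le\Delta$. Hence
$$E e^{|Y-EY|/(10\Delta)}\le \frac{e^{1/10}}{1-\sqrt{12}/10}<2 .$$
As $H-EH=E(Y-EY\mid X)$, Jensen's inequality gives (a).

For (b), note that $P(|\Gamma|\le1)>0.6$ and
$$P(a\le H\le a+r)\,P(|\Gamma|\le1)\le P(a-1\le Y\le a+r+1)\le\sqrt2\,(r+2)/\Delta .$$

For (c), Riemann sums exhibit $H$ as a limit of convex functions of Gaussian vectors. By Theorem 2.3 and convergence of quantiles, $H$ has the law of $g(\mathsf N)$ with $g$ convex and nondecreasing. Since $P\{g(0)\le H\le g(1)\}\ge1/3$, part (b) gives $g(1)-g(0)\ge\Delta/9-2\ge\Delta/20$. By convexity, for $r\ge1$,
$$g(r)\ge g(0)+r\Delta/20\ge EH+(r/20-1)\Delta .$$
It remains to note that $P(\mathsf N\ge r)\ge e^{-2r^2}$.

Part (d) is Borell's inequality for seminorms under a log-concave law [10]. ∎

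The constants do not depend on the dimension, the length, the temperature or the covariance. Along any sequence of models with $\Delta\to\infty$, the variables $(H-EH)/\Delta$ are tight, and every limit point has variance one and a bounded density.

*Zero temperature.* Replace $(X,Q)$ by $(\beta X,\beta Q)$ and let $\beta\to\infty$. If $X-Q$ has an almost surely unique maximizer, then $S$ converges in probability to that maximizer and $Y/\beta$ to the maximum. Taking $X=W$ and $Q(t)=t^2$ recovers the theorem of [5]. For stationary $X$, the ground state energy is itself bi-log-concave.

## 3. The scaling relations

We return to (1.1). Assume that $F_1(x)$ and $F_1(y)$ are uncorrelated whenever $|x-y|\ge R_0$. In this section, positive constants depend only on $d$ and the law of $F_1$, and $L=\log(2n)$. The Gaussian Poincaré inequality gives $1\le\Delta_n\le C\sqrt n$.

Put $m_n=Eh_n$ and, for $0\le\theta\le1$,
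$$\mu=\lim_{n}\frac{m_n}n,\qquad \Lambda(\theta)=\lim_n\frac1n\log Ee^{\theta h_n}-\theta\mu .$$
Both limits exist, as shown below. The function $\Lambda$ is convex and nonnegative, with $\Lambda(0)=0$. The scale predicted by the replica method is $T_n$, where
$$1/T_n=\sup\{\theta\in[0,1]:n\Lambda(\theta)\le1\}.$$

**Theorem 3.1.** *In every dimension $d\ge1$, and for every $n\ge2$,*

(a) $0\le n\mu-m_n\le C\Delta_nL$;

(b) $cT_n/L\le\Delta_n\le CT_nL$;

(c) $c\,\Delta_nL^{-11}\le\sigma_n^2/n\le C\Delta_nL^3$.

Part (a) bounds the nonrandom fluctuation by the random one. Bounds in terms of $\sqrt n$ are classical; see Alexander and Zygouras [2]. Parts (b) and (c) give the following at once.

**Corollary 3.1.** *Let $\chi$ and $\xi$ be the upper limits of $\log\Delta_n/\log n$ and $\log\sigma_n/\log n$. Then $\chi=2\xi-1$, and the same identity holds for the lower limits. For $0<p<\infty$, we have $\Delta_n=n^{1/p+o(1)}$ if and only if $\Lambda(\theta)=\theta^{p+o(1)}$ as $\theta\downarrow0$.*

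For comparison, Das and Tsai [16] computed $\Lambda(\theta)=\theta^3/24$ for the continuum polymer in white noise, where $\chi=1/3$.

For $i<j$, let $h_{i,j}(x,y)$ be the logarithm of the expectation of $\exp\sum_{i<k<j}F_k(S_k)$ under the bridge from $(i,x)$ to $(j,y)$. Shifting the fields along the straight line from $(i,x)$ to $(j,y)$ shows that $h_{i,j}(x,y)$ has the law of $h_{j-i}$. For $0<k<n$, the Markov property gives
$$e^{h_n}=\int\exp\{h_{0,k}(0,y)+F_k(y)+h_{k,n}(y,0)\}\,q(dy),\tag{3.1}$$
where $q=N(0,vI_d)$ and $v=k(n-k)/n$. By (3.1) and Jensen's inequality, the sequences $m_n$ and $\log Ee^{\theta h_n}$ are superadditive for $0\le\theta\le1$. Both are at most $Cn$. So the two limits exist and are suprema over $n$.

**Proposition 3.1.** *The function $h_{0,n}(x,y)+\frac12(|x|^2+|y|^2)$ is convex. For every unit cube $K\subset\mathbb R^{2d}$,*
$$E\exp\Big\{\frac1{30\Delta_n}\sup_{(x,y)\in K}\big(|h_{0,n}(x,y)-m_n|+|F_n(y)|\big)\Big\}\le C.\tag{3.2}$$

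*Proof.* For $n=1$ we have $h_{0,1}=0$, and the claim follows from Fernique's theorem. Let $n\ge2$, and let $p_n$ be the $N(0,nI_d)$ density. The function
$$p_n(y-x)\exp\{h_{0,n}(x,y)+(|x|^2+|y|^2)/2\}$$
is an integral of $e^{\langle x,x_1\rangle+\langle y,x_{n-1}\rangle}$ against a positive measure that does not depend on $(x,y)$. It is therefore log-convex. Since $-\log p_n(y-x)$ is convex, the first assertion follows.

A convex function on $K$ is bounded above by its values at the corners. Reflection through the center of $K$ then bounds it below. Hence
$$\sup_K|h_{0,n}-m_n|\le3\max|h_{0,n}-m_n|+d/2,$$
where the maximum is over the corners and the center. Apply Corollary 2.1(a) at these points. The field $F_n$ is independent of $h_{0,n}$, and its supremum over a unit cube has all exponential moments. ∎

*Proof of Theorem 3.1(a) and (b).* We use a fractional moment bound in the manner of Comets and Vargas [14]. Let $\theta=1/(30\Delta_n)<1$.

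Split a path of length $Jn$ into $J$ blocks of length $n$. Decompose the integral over the intermediate positions into unit cubes, and use $(\sum a_i)^\theta\le\sum a_i^\theta$. The blocks are independent, so (3.2) gives
$$p_{Jn}(0)^\theta\,Ee^{\theta h_{Jn}}\le\Big(Ce^{\theta m_n}\sum_{z\in\mathbb Z^d}\ \sup_{|u-z|_\infty\le1}p_n(u)^\theta\Big)^J\le\big(Ce^{\theta m_n}(n/\theta)^{d/2}\big)^J .$$
Let $J\to\infty$ and recall that $\theta\ge c/\sqrt n$. We obtain
$$n\Lambda(\theta)+\theta(n\mu-m_n)\le C_1L .$$
Both terms on the left are nonnegative. The bound on the second is (a). Taking $C_1L\ge1$, convexity gives $n\Lambda(\theta/(C_1L))\le1$. Thus $T_n\le30C_1\Delta_nL$.

For the other half of (b), let $s=C_2L$ with $C_2$ large. If $\Delta_n\le s$, there is nothing to prove, because $T_n\ge1$. Otherwise take $\theta=s/\Delta_n<1$. Corollary 2.1(c) with $r=s/80$ gives
$$\log Ee^{\theta(h_n-m_n)}\ge s(r/20-1)-2r^2=s^2/3200-s .$$
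By superadditivity and (a),
$$n\Lambda(\theta)\ge s^2/3200-s-CsL>1$$
once $C_2$ is large enough. Since $\Lambda$ is nondecreasing, $T_n\ge\Delta_n/(C_2L)$. ∎

By convexity of $\Lambda$, we have $T_i\le3T_j$ whenever $i\le3j$. Part (b), which holds trivially for length one, therefore implies
$$\Delta_i\le C\Delta_jL^2\qquad\text{whenever } i\le3j \text{ and } i,j\le n.\tag{3.3}$$

**Proposition 3.2.** *For $n\ge2$, we have $cn\le\sigma_n^2\le Cn\Delta_nL^3$.*

*Proof.* Fix $k$, and let $U(y)$ be the exponent in (3.1) minus $m_k+m_{n-k}$. Under the polymer measure, $S_k$ has law $\rho=e^Uq/q(e^U)$.

Shifting the fields along a tent-shaped path shows that $U$ is a stationary field. Now
$$\log\rho(e^{\langle u,y\rangle})=\tfrac12v|u|^2+\log q\big(e^{U(\cdot+vu)}\big)-\log q(e^U),$$
and the last two terms have the same mean. Jensen's inequality gives
$$\log Ee^{\langle u,S_k\rangle}\ge\tfrac12v|u|^2 .$$
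The left side is finite near $u=0$, by log-concavity. Expanding at $u=0$ yields $ES_k=0$ and $E|S_k|^2\ge dv$. The choice $k=\lfloor n/2\rfloor$ proves the lower bound.

Let $D=\max_{j\le n}\Delta_j$. Sum (3.2) over unit cubes indexed by $z\in\mathbb Z^d$, with weights $(1+|z|)^{-d-1}$, and take logarithms. This gives
$$|U(y)|\le CD\{\log(2+|y|)+\Xi\}\quad\text{for all }y,$$
where $\Xi\ge0$ and $E\Xi\le C$. The relative entropy of $\rho$ with respect to $q$ equals $\rho(U)-\log q(e^U)$, which is at most $\rho(U)-q(U)$. Since $q(e^{|y|^2/4v})=2^{d/2}$, the entropy inequality gives
$$\rho(|y|^2)\le4v\{\rho(U)-q(U)+\tfrac d2\log2\}.$$
Taking expectations, we see that the finite number $s=E|S_k|^2$ satisfies
$$s\le CnD\{\log(2+s)+L\}.$$
As $D\le C\sqrt n$, this forces $s\le CnDL$. Finally, $D\le C\Delta_nL^2$ by (3.3). ∎

It remains to prove the lower bound in (c). Comparison with a displaced tube is a standard device [12, 19]. Here we apply it to rare events. Corollary 2.1(c) makes a very favorable displaced tube possible, while Corollary 2.1(d) makes a visit to it too unlikely unless $\sigma_n$ is large.

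*Proof of Theorem 3.1(c).* Let $k=\lfloor n/3\rfloor$ and $j=n-2k$. By Proposition 3.2 and (3.3), we may assume that $n$ is large and that $\Delta_j\ge40$. Write $h'=h_{k,n-k}$ and $\eta=C_3\Delta_jL^3$.

Let $\mathcal O$ be the event that, for all $|y|\le n^2$,
$$|h_{0,k}(0,y)+F_k(y)-m_k|\le\eta,\qquad |F_{n-k}(y)+h_{n-k,n}(y,0)-m_k|\le\eta .$$
Use (3.2), its time reversal, (3.3) and a union bound. For $C_3$ large they give
$$P(\mathcal O)\ge\tfrac12,\qquad P\Big(\sup_{|x|,|y|\le n^2}h'(x,y)\le m_j+\eta\Big)\ge\tfrac12.\tag{3.4}$$
The event $\mathcal O$ is independent of the middle fields $F_i$, $k<i<n-k$.

Let $w=C_4\sigma_nL^6$, where $C_4$ will be chosen last. By Proposition 3.2, we have $\max(1,R_0)\le w\le n^2/4$ for large $n$. Define
$$\mathcal T=\{|S_i|\le w\text{ for }k\le i\le n-k\},\qquad G=\log\mathbf E\Big[\mathbf 1_{\mathcal T}\exp\sum_{k<i<n-k}F_i(S_i)\Big].$$
Let $G'$ be the same quantity for the fields $F_i(\cdot+3we_1)$. The two tubes are at distance $w\ge R_0$, so $G$ and $G'$ are independent and have the same law. By (3.4), $P(G\le m_j+\eta)\ge1/2$. By Corollary 2.1(d) and Markov's inequality,
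$$P\{\nu(\mathcal T)<1/2\}\le\delta:=4n\exp(-cC_4L^6).\tag{3.5}$$

On $\mathcal O$ the following three inequalities hold:
$$h_n-2m_k\le G+2\eta+1\qquad\text{if }\nu(\mathcal T)\ge1/2,\tag{3.6}$$
$$h_n-2m_k\ge G'-2\eta-15w^2/k,\tag{3.7}$$
$$h_n-2m_k\ge h'(0,0)-2\eta-CL.\tag{3.8}$$

For (3.6), restrict (1.1) to $\mathcal T$ and integrate out the first and last $k$ steps.

For (3.7), restrict instead to paths with $S-\psi\in\mathcal T$, where
$$\psi_i=3we_1\min\{i/k,\ 1,\ (n-i)/k\}.$$
Integrate out the two ends and shift the bridge by $\psi$. The Gaussian density changes by the factor
$$\exp\{-(3w/k)\langle e_1,S_k+S_{n-k}\rangle-9w^2/k\},$$
which is at least $e^{-15w^2/k}$ on $\mathcal T$.

For (3.8), restrict $(S_k,S_{n-k})$ to the unit ball of $\mathbb R^{2d}$, where its density under the bridge is at least $cn^{-d}$. By the convexity in Proposition 3.1, the average of $h'$ over this ball is at least $h'(0,0)-1/2$. Jensen's inequality gives (3.8).

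We may take $C_3$ so large that $CL+1\le\eta$. Since $\mathcal O$ is independent of $(G,G',h')$, statements (3.4)–(3.8) give
$$P(G<G'-5\eta-15w^2/k)\le2\delta,\qquad P(G<h'(0,0)-5\eta)\le2\delta .$$
The first bound, the independence of $G$ and $G'$, and $P(G\le m_j+\eta)\ge1/2$ imply
$$P(G'>m_j+6\eta+15w^2/k)\le4\delta .$$
The same holds for $G$. The second bound then yields
$$P\{h'(0,0)>m_j+11\eta+15w^2/k\}\le6\delta.\tag{3.9}$$
On the other hand, Corollary 2.1(c) with $r=260C_3L^3$ gives
$$P\{h'(0,0)\ge m_j+12\eta\}\ge\exp\{-2(260C_3)^2L^6\}.\tag{3.10}$$
Choose $C_4$ so that the right side of (3.10) exceeds $6\delta$. Then (3.9) forces $15w^2/k\ge\eta$. By (3.3), $\eta\ge c\Delta_nL$. Hence $\sigma_n^2\ge cn\Delta_nL^{-11}$. ∎

## 4. The KPZ limit laws are log-concave

Let $\zeta$ be space-time white noise on $\mathbb R\times\mathbb R$, and let $\mathsf Z(s,x;t,y)$ be the fundamental solution of
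$$\partial_t\mathsf Z=\tfrac12\partial_y^2\mathsf Z+\mathsf Z\zeta .$$
The continuum polymer of Alberts, Khanin and Quastel [1] is a path $S$ on $[0,t]$ started at $0$. Its finite-dimensional densities are proportional to products of $\mathsf Z$. We consider three terminal conditions:

- *pinned:* $S(t)=0$;
- *free:* no constraint on $S(t)$;
- *stationary:* the free polymer reweighted by $e^{W(S(t))}$, with $W$ independent of $\zeta$.

Put $\kappa_t=2^{1/3}t^{2/3}$.

**Theorem 4.1.**

(a) *For each $t>0$ and each terminal condition, the annealed law of $S$ is log-concave on $C[0,t]$.*

(b) *The law of the directed geodesic $\Pi$ is log-concave on $C[0,1]$. The density of $\mathcal M$ and the function $f_{\rm KPZ}$ are log-concave.*

(c) *Let $f_t$ be the annealed density of $S(t)$ in the free or the stationary case, and let $f$ be the density of $\mathcal M$ or of $\mathcal K$, respectively. For some $a>0$,*
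$$\sup_{u}e^{a|u|}\,|\kappa_tf_t(\kappa_tu)-f(u)|\longrightarrow0\qquad(t\to\infty).$$

The proof uses the following known results.

**Theorem 4.2** (Das and Zhu [17], Wu [34]). *As $t\to\infty$,*
$$(t/2)^{-1/3}\{\log\mathsf Z(0,0;t,\kappa_tu)+t/24\}\Rightarrow\mathcal A(u)-u^2$$
*in the locally uniform topology. Under the annealed law, $S(t\,\cdot)/\kappa_t\Rightarrow\Pi$ in the pinned case, and $S(t)/\kappa_t\Rightarrow\mathcal M$ in the free case.*

**Theorem 4.3** (Balázs, Quastel and Seppäläinen [6]; Gu and Komorowski [24]). *In the stationary case, $f_t(x)$ is the two-point function $E[\mathsf u(t,x)\mathsf u(0,0)]$ of the stationary stochastic Burgers equation. Moreover, $\int|x|f_t(x)\,dx\le Ct^{2/3}$ for large $t$.*

**Proposition 4.1** (Cule and Samworth [15], Proposition 2). *If log-concave densities $g_n$ converge weakly to a continuous density $g$, then $\sup_ue^{a|u|}|g_n(u)-g(u)|\to0$ for some $a>0$.*

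*Proof of Theorem 4.1.* (a) Let $\rho_\varepsilon$ be a smooth, symmetric, compactly supported mollifier. With $\tau=t/n$, put
$$F_k(x)=\int_{(k-1)\tau}^{k\tau}\!\int\rho_\varepsilon(x-y)\,\zeta(ds,dy).$$
Reweight a Brownian motion or bridge $B$ by
$$\mathcal E_n(B)=\exp\Big\{\sum_{k\le n}F_k(B_{k\tau})-\tfrac t2\|\rho_\varepsilon\|_2^2\Big\},$$
and also by $e^{W(B_t)}$ in the stationary case. Theorem 2.1(a) applies to the positions at the times $k\tau$, since adding $W(x_n)$ preserves stationarity of increments. Between these times the path is the linear interpolation plus independent Brownian bridges. Its annealed law is therefore log-concave.

For each continuous path $B$, the weight $\mathcal E_n(B)$ converges in $L^2$ as $n\to\infty$ to the Feynman–Kac weight for the mollified noise. Its second moment is bounded uniformly in $n$ and $B$. So the unnormalized path measures converge in expected total variation.

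Next let $\varepsilon\to0$. The mollified fundamental solutions converge to $\mathsf Z$ in $L^2$ at fixed arguments, by Bertini and Cancrini [9]. Their means are heat kernels, and they are independent over disjoint time intervals. By dominated convergence, the unnormalized finite-dimensional densities converge in $L^1(P\otimes dy)$.

The weight $e^{W(y)}$ does not affect either limit, because it is independent of $\zeta$ and has mean $e^{|y|/2}$. The limiting total masses are almost surely positive [1]. Hence the annealed finite-dimensional laws converge, and (a) follows.

(b) For $\Pi$ and $\mathcal M$, combine (a) with Theorem 4.2.

In the stationary case, the density of $S(t)/\kappa_t$ given $(\zeta,W)$ is proportional to $\exp\{(t/2)^{1/3}\mathfrak g_t(u)\}$. By Theorem 4.2 and Brownian scaling, $\mathfrak g_t$ converges in law, locally uniformly, to $\mathcal A(u)+\sqrt2W(u)-u^2$. Thanks to its independent Brownian part, this process has an almost surely unique maximizer on each interval $[-R,R]$ and on $\mathbb R$.

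Under a Skorokhod coupling, the polymer law conditioned on $[-R,R]$ therefore concentrates at the maximizer over that interval. Theorem 4.3 gives tightness of $S(t)/\kappa_t$. Letting $R\to\infty$, we get $S(t)/\kappa_t\Rightarrow\mathcal K$. Thus $\mathcal K$ is log-concave.

(c) The supports of $\mathcal M$ and $\mathcal K$ are unbounded in both directions. For $\mathcal M$ this follows from symmetry and the tail bound of Quastel and Remenik [33]. For $\mathcal K$, add to $W$ a large smooth bump at any chosen location and use the Cameron–Martin theorem. A log-concave law with such a support has a positive continuous density. Proposition 4.1 now applies. ∎

**Corollary 4.1.** *The two-point function of the stationary stochastic Burgers equation is log-concave in space at every positive time. After rescaling, it converges uniformly to $f_{\rm KPZ}$, and all its moments converge.*

This is the pointwise form of the scaling law of [31]. Borodin, Corwin, Ferrari and Vető [11] identified the limit of the one-point height distribution. As far as we know, convergence of the two-point function was previously available only after integration in space.

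## 5. Discussion and open problems

The limit $n\to\infty$ in the proof of Theorem 4.1(a) works in every dimension, and bi-log-concavity survives it. So Corollary 2.1(a) and (b) hold for the KPZ equation on $\mathbb R^d$ driven by spatially mollified white noise, with flat or narrow-wedge initial data.

The argument of Section 2 has a finite analogue. Suppose that a Gaussian family $(X_\sigma)_{\sigma\in\Sigma}$ is invariant in law under a group acting transitively on the finite set $\Sigma$, and put $\mathcal Z=\sum_\sigma e^{X_\sigma}$. For any fixed $\sigma$, the density of $\log\mathcal Z+\Gamma$ is
$$|\Sigma|\,e^{-y}E\exp\{X_\sigma-e^{-y}\mathcal Z\},$$
which is log-concave by Theorem 2.2. Thus Corollary 2.1(a)–(c) hold for the Sherrington–Kirkpatrick and Edwards–Anderson free energies with Gaussian couplings and no external field.

Our method needs a symmetry that carries any configuration to any other, so it does not apply to nearest-neighbor lattice polymers. Theorem 3.1 does not determine $\chi$ or show that its upper and lower versions agree. It does reduce both problems to the behavior of the single convex function $\Lambda$ at the origin.

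Three further questions remain.

(a) Can the logarithms in Theorem 3.1 be removed when $\chi>0$? For planar first-passage percolation, [8] obtains bounds up to constants.

(b) Is the density of $Y$ in Theorem 2.1(b) log-concave, as it is in the finite transitive case?

(c) Are $f_{\rm KPZ}$ and the density of $\mathcal M$ strongly log-concave? This is the counterpart of the conjecture of [5], and we expect the answer to be yes.
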